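\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\tu}{\tilde u}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Critical mass Keller--Segel dynamics in $L^1$]{Sharp long-time dynamics for the 2D Keller--Segel equation at critical mass without moment assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large time behaviour of every solution of mass $8\pi$ of the parabolic-elliptic Keller--Segel equation on the plane. The initial datum is only assumed to be nonnegative and integrable. At every time $t>0$ the solution lies within $C/t$ in $L^\infty$ of a stationary state, with $C$ universal, and the difference tends to zero in $L^1$. The scale of this state obeys the law $8\pi\lambda^2(\log(t/\lambda^2)+O(1))=\mu(t)$, where $\mu(t)$ is an explicit truncated second moment of the datum. The remainder is bounded from above and from below. For data with finite second moment, this improves the rate $t^{-1+\epsilon}$ of Buseghin and Collot to the optimal rate $o(t^{-1})$. For general data, it gives necessary and sufficient conditions for infinite time blow-up, for convergence to a given stationary state, and for spreading. It also shows that ancient solutions of critical mass are stationary.
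\end{abstract}

\maketitle

\section{Introduction}

\subsection{Critical mass solutions on the plane and main result}

This article concerns the Keller--Segel equation
\begin{equation}\label{KS}
\partial_tu=\Delta u-\nabla\cdot(u\nabla\Phi_u),\qquad
\nabla\Phi_u(x)=-\frac1{2\pi}\int_{\R^2}\frac{x-y}{|x-y|^2}u(y)\,dy,\qquad u(0)=u_0\ge0,
\end{equation}
which models chemotactic aggregation and self-gravitating Brownian particles. It conserves the mass $M=\int u$, and is invariant under translations and under the mass-preserving scaling $u\mapsto R^2u(R^2t,Rx)$. For $u_0\in L^1(\R^2)$ the solution is global exactly when $M\le8\pi$; see Wei \cite{W} and the earlier works \cite{BDP,BCM}. The critical mass $8\pi$ is that of the stationary states, or solitons,
\[
U_{\lambda,\xi}(x)=\frac1{\lambda^2}U\Big(\frac{x-\xi}\lambda\Big),\qquad U(y)=\frac8{(1+|y|^2)^2}.
\]

Suppose first that $M=8\pi$ and that $u_0$ has a finite second moment, and write
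\begin{equation}\label{moments}
x^*=\frac1{8\pi}\int xu_0,\qquad \mu_\infty=\int|x-x^*|^2u_0 .
\end{equation}
The solution then concentrates at $x^*$ in infinite time \cite{BCM}. Stable examples with a precise description were built in \cite{GM,DdPDMW}. Buseghin and Collot \cite[Theorem 1.1]{BC1} recently proved that all such solutions are of the form $u=U_{\lambda(t),\xi(t)}+\tu$ with, for every $\epsilon>0$,
\begin{equation}\label{BCresult}
\lambda^2\sim\frac{\mu_\infty}{8\pi\log t},\qquad
\|\tu\|_{L^1}+\lambda^2\|\tu\|_{L^\infty}\lesssim_{u,\epsilon}t^{-1+\epsilon},\qquad
|\xi-x^*|\lesssim_{u,\epsilon}t^{-1/2+\epsilon}.
\end{equation}
Other behaviours occur when the second moment is infinite. Data with finite relative entropy with respect to a soliton converge to a soliton \cite{BCC,CF,LGNY1}, while some solutions oscillate forever \cite{NS,LGNY2}. We know of no previous description of general $L^1$ solutions.

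We remove the moment assumption and the loss $t^\epsilon$ from \eqref{BCresult}. The role of $\mu_\infty$ is taken by the \emph{truncated second moment}
\begin{equation}\label{def:mu}
\mu(t)=\min_{a\in\R^2}\int\phi_t(x-a)u_0(x)\,dx,\qquad \phi_t(x)=4t\big(1-e^{-|x|^2/4t}\big).
\end{equation}
We call $a(t)$ a minimizer, that is, a maximum point of $e^{t\Delta}u_0$. For any $u_0$ of mass $8\pi$, the ratio $\mu(t)/t$ decreases continuously from $32\pi$ to $0$. The parameters of the soliton are read off the solution: $\xi(t)$ is any maximum point of $u(t)$, and
\begin{equation}\label{decomp}
\frac8{\lambda(t)^2}=\|u(t)\|_{L^\infty},\qquad \tu(t)=u(t)-U_{\lambda(t),\xi(t)},\qquad
D(t)=\inf_{\lambda',\xi'}\|u(t)-U_{\lambda',\xi'}\|_{L^1}.
\end{equation}

\begin{theorem}[Large time asymptotics for all data of critical mass]\label{main}
There are universal constants $C,\eps_*>0$ with the following property. Let $u$ solve \eqref{KS} with $0\le u_0\in L^1(\R^2)$ and $\int u_0=8\pi$. Then
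\begin{equation}\label{main:univ}
\|\tu(t)\|_{L^\infty}\le\frac Ct\qquad\text{for all }t>0 .
\end{equation}
Define $t_*$ by $\mu(t_*)=\eps_*t_*$. For $t\ge t_*$ the points $\xi(t)$ and $a(t)$ are unique, $\mu$ is smooth, and the scale and the position satisfy
\begin{equation}\label{main:law}
\Big|\frac{\mu(t)}{8\pi\lambda(t)^2}-\log\frac t{\lambda(t)^2}\Big|\le C,\qquad
|\xi(t)-a(t)|\le C\frac{\mu(t)}{\sqrt t}.
\end{equation}
For $t\ge t_*$ the remainder satisfies
\begin{equation}\label{main:rate}
\|\tu(t)\|_{L^1}+\mu(t)\|\tu(t)\|_{L^\infty}\le C\Big(\mu'(t)+\frac{\lambda(t)^2}t\Big),
\end{equation}
and both terms on the right are needed, in the sense that
\begin{equation}\label{main:lower}
\mu'(t)\le C\Big(D(t)+\frac{\lambda(t)^2}t\Big),\qquad
\frac{\lambda(t)^2}t\le C\big(D(t)+\mu'(t)\big).
\end{equation}
\end{theorem}

\begin{remark}
Since $\mu'\le\mu/t$, every solution of mass $8\pi$ satisfies, as $t\to\infty$,
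\begin{equation}\label{simple}
\|\tu(t)\|_{L^1}+\lambda(t)^2\|\tu(t)\|_{L^\infty}\lesssim\frac{\mu(t)}t\to0,\qquad
\lambda(t)^2\sim\frac{\mu(t)}{8\pi\log(t/\mu(t))}.
\end{equation}
The constants $C$ and $\eps_*$ come from compactness arguments and are not explicit. We do not claim that our bounds on the position are optimal.
\end{remark}

\noindent\textbf{Optimal rates for a finite second moment.} The possibility of reaching the rate $t^{-1}$ in \eqref{BCresult} is raised in \cite{BC1,BC2}. Theorem \ref{main} gives the following answer.

\begin{corollary}\label{cor:finite}
Assume that $M=8\pi$ and $\int|x|^2u_0<\infty$.
\begin{enumerate}
\item As $t\to\infty$, we have $\lambda^2\sim\mu_\infty/(8\pi\log t)$ and
\[
\|\tu(t)\|_{L^1}+\|\tu(t)\|_{L^\infty}=o(t^{-1}),\qquad|\xi(t)-x^*|=o(t^{-1/2}).
\]
\item For every positive function $\omega(t)\to0$ there is such a datum with $\limsup_{t\to\infty}tD(t)/\omega(t)=\infty$.
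\item If $\int|x|^2\log(2+|x|)u_0<\infty$, then for large $t$
\[
D(t)\approx\|\tu(t)\|_{L^1}\approx\frac{\mu_\infty}{t\log t},\qquad\|\tu(t)\|_{L^\infty}\lesssim\frac1{t\log t},
\]
and, with $\gamma$ the Euler--Mascheroni constant,
\[
\frac{\mu_\infty}{8\pi\lambda(t)^2}=\log t+\log\log t+\log\frac{32\pi}{\mu_\infty}-\gamma+o(1).
\]
\end{enumerate}
\end{corollary}

\noindent\textbf{Rigidity of ancient solutions.} Chen, Li and Wang \cite{CLW} conjectured that entire solutions of finite mass do not depend on time. The bound \eqref{main:univ} proves this in the class of mild solutions.

\begin{corollary}\label{cor:ancient}
Let $u\not\equiv0$ be a nonnegative mild solution of finite mass $M$. Assume either that $u$ is defined for all $t\le0$ and $M\le8\pi$, or that $u$ is defined for all $t\in\R$. Then $u\equiv U_{\lambda,\xi}$ for some fixed $\lambda$ and $\xi$.
\end{corollary}

\subsection{Classification of the dynamics by the tail of the datum}

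The law \eqref{main:law} yields criteria for each asymptotic regime, and in particular the exact basin of attraction of each soliton.

\begin{corollary}\label{cor:class}
Assume that $M=8\pi$ and let $I(R)=\int\min(|x|^2,R^2)u_0$. The limits below are as $t\to\infty$ and $R\to\infty$.
\begin{enumerate}
\item \textbf{Concentration.} $\|u(t)\|_{L^\infty}\to\infty$ if and only if $I(R)/\log R\to0$.
\item \textbf{Convergence.} $u(t)\to U_{\lambda_0,x_0}$ in $L^1\cap L^\infty$ if and only if $I(R)/\log R\to16\pi\lambda_0^2$ and $x_0=x^*$. (The first condition makes the first moment finite.)
\item \textbf{Spreading.} $\|u(t)\|_{L^\infty}\to0$ if and only if $I(R)/\log R\to\infty$. For instance, if $\int_{|x|>R}u_0\sim cR^{-\beta}$ with $c>0$ and $0<\beta<2$, then
\[
\lambda(t)^2\sim\frac{c\,\Gamma(1-\beta/2)}{4\pi\beta}\,\frac{(4t)^{1-\beta/2}}{\log t}.
\]
\end{enumerate}
\end{corollary}

The tail of the datum is also known to select the scale in the equivariant harmonic map heat flow; see \cite{GNT,JK} for degree two and the constructions of \cite{WZZ} for degree one. Here no symmetry is assumed.

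\subsection{Strategy, novelties, and organization of the article}

\subsubsection{Outline of the proof} There are three steps.

\smallskip
\noindent\textbf{Step 1.} \emph{Emergence of a soliton.} If $t\|u(t)\|_{L^\infty}$ is large, then $u$ has been close to a soliton at some earlier time. The free energy may be infinite, so we prove this with a truncated free energy, applied to a bounded ancient limit.

\smallskip
\noindent\textbf{Step 2.} \emph{The universal bound.} We prove \eqref{main:univ} by contradiction, rescaling at a time where it fails the most. The rescaled soliton is very small and moves slowly, so that explicit barriers are available. The radial part of the remainder is controlled through a Pohozaev-type quantity, which solves a heat equation with an absorbing core and thereby gains a logarithm. The non-radial part is excluded by a linear Liouville theorem.

\smallskip
\noindent\textbf{Step 3.} \emph{The law for the scale.} At critical mass, $\int\phi_{T-t}u(t)$ is conserved up to an error that is quadratic in a truncated \emph{first} moment. This links $u_0$ directly to $\lambda(T)$. Iterating the estimates of Step 2 then gives \eqref{main:rate}.

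\subsubsection{Novelties and borrowed ideas} The proof uses neither \eqref{BCresult} nor an approximate solution. Its main new points are the almost conservation law of Lemma \ref{lem:gauss}, the decay estimate of Proposition \ref{prop:key}, and the choice of rescaling in Step 2. That choice rules out the fast oscillations of the parameters, which are a central difficulty in \cite{BC1}.

Several ideas come from earlier work. The symmetrized weak formulation goes back to \cite{SS}, and testing it with backward Gaussians is the idea behind Wei's monotonicity formula \cite{W}. The extraction of a soliton from vanishing dissipation and the use of localized first moments follow \cite{BC1}. Universal bounds by rescaling are in the spirit of \cite{PQS}, and linear Liouville theorems are used in a similar way in \cite{DdPW,DdPDMW}. The quadratic form in Lemma \ref{lem:form} is that of \cite{RS}. Our Pohozaev quantity is an analogue of the Bogomolny-type variable used in \cite{GNT}.

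\subsubsection{Organization} Sections \ref{sec:notation} and \ref{sec:prelim} contain notation and preliminary estimates. Step 1 is carried out in Section \ref{sec:seq}, Step 2 in Sections \ref{sec:linear} and \ref{sec:universal}, and Step 3 in Section \ref{sec:refined}.

\section{Notation}\label{sec:notation}

We write $a\wedge b=\min(a,b)$, $\langle y\rangle=\sqrt{1+|y|^2}$, $B_r=B_r(0)$ and $\Lambda f=2f+y\cdot\nabla f$. The cut-off $\chi$ is smooth and radial, takes values in $[0,1]$, equals $1$ on $B_1$ and vanishes outside $B_2$. Constants in $\lesssim$, $\approx$ and $O(\cdot)$ are universal unless stated otherwise. We set $X=L^{3/2}\cap L^\infty$, so that by H\"older's inequality
\begin{equation}\label{field}
\|\nabla\Phi_f\|_{L^\infty}\lesssim\|f\|_X .
\end{equation}
The weight $\phi_t$ is increasing and concave in $t$, the ratio $\phi_t/t$ decreases in $t$, the function $\sqrt{\phi_t}$ is $1$-Lipschitz in $x$, and
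\begin{equation}\label{phi}
\phi_t\approx|x|^2\wedge t,\qquad\partial_t\phi_t\approx\frac{|x|^4}{t^2}\wedge1 .
\end{equation}

Unless another mass is specified, a \emph{solution} is a nonnegative mild solution of mass $8\pi$. It is \emph{regular} on an interval if it is continuous there with values in $W^{j,1}\cap W^{j,\infty}$ for all $j$. With $\lambda$ as in \eqref{decomp}, we set
\[
d(t)=\inf_{z\in\R^2}\|\lambda^2u(t,z+\lambda\,\cdot)-U\|_X,\qquad n(t)=\frac{d(t)}{\lambda(t)^2}.
\]
The quantities $\lambda$, $d$ and $n$ depend continuously on $u(t)\in L^1\cap L^\infty$. When $u$ has a unique and nondegenerate maximum point at times near $t$, the parameters are differentiable and we set
\[
\cN(t)=\|\tu(t,\xi+\lambda\,\cdot)\|_X+\|\tu(t,\xi+\lambda\,\cdot)\|_{C^3}+\frac{|\dot\lambda|+|\dot\xi|}\lambda\ \ge n(t).
\]
A bound on $\cN(t)$ always includes the assertion that it is defined. Note that $d$ is scale invariant, that $n$ and $\cN$ scale like $1/t$, and that
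\begin{equation}\label{ortho}
\tu(t,\xi(t))=0,\qquad\nabla\tu(t,\xi(t))=0 .
\end{equation}

\section{Well-posedness, truncated moments and parabolic regularization}\label{sec:prelim}

\subsection{Known results}

Besides standard linear elliptic and parabolic theory, we use the following facts.
\begin{itemize}
\item[(F1)] For $0\le u_0\in L^1$ there is a unique maximal mild solution. It is continuous in $L^1$, nonnegative, of constant mass $M$, and regular for $t>0$. It is global if and only if $M\le8\pi$. See \cite{W}, and \cite{BC2} for the regularity.
\item[(F2)] A bound on $u$ in $L^1\cap L^\infty$ over $[t-1,t]$ implies bounds on all its space-time derivatives in $L^1\cap L^\infty$ at time $t$; see \cite[Lemma 3.3]{BC1}.
\item[(F3)] If $v>0$ is smooth and integrable on $\R^2$ and $-\Delta\log v=v$, then $v$ is a soliton \cite{CL}.
\end{itemize}

\subsection{Truncated moments}

If $\psi$ is bounded with its first two derivatives, symmetrization gives
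\begin{equation}\label{weak}
\frac d{dt}\int\psi u=\int u\Delta\psi-\frac1{4\pi}\iint\frac{(x-y)\cdot(\nabla\psi(x)-\nabla\psi(y))}{|x-y|^2}u(x)u(y)\,dx\,dy .
\end{equation}

\begin{lemma}\label{lem:moments}
No solution of mass $M\in(0,8\pi)$ exists on $(-\infty,0]$. A solution of mass $8\pi$ satisfies, for all $a$, $R$, $s$, $t$,
\begin{gather}
\lambda(t)^2\wedge R^2\lesssim\int(|x-a|^2\wedge R^2)u(t)\lesssim e^{C|t-s|/R^2}\int(|x-a|^2\wedge R^2)u(s),\label{second}\\
\Big|\frac d{dt}\int x\chi u\Big|\lesssim\int_{|x|>1}u .\label{first}
\end{gather}
\end{lemma}

\begin{proof}
Take a smooth $\psi\approx|x|^2\wedge1$, equal to $|x|^2$ on $B_1$ and constant outside $B_2$. The integrands in \eqref{weak} are bounded, and agree with those for $|x|^2$ when $x,y\in B_1$. Hence, for $M\le8\pi$,
\[
\Big|\frac d{dt}\int\psi u-4M\Big(1-\frac M{8\pi}\Big)\Big|\lesssim\int_{|x|>1}u\lesssim\int\psi u .
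\]
The same argument with $x\chi$ gives \eqref{first}. If $M=8\pi$, Gronwall's lemma and the symmetries give the second inequality in \eqref{second}. The first holds because $B_{\lambda/2}(a)$ carries a mass at most $2\pi$.

If $0<M<8\pi$ and $u$ is ancient, Gronwall's lemma on $[-1,0]$ applied to $R^2u(R^2t,Rx)$ gives $\int\psi(x/R)u(0)\ge c(M)>0$ for all $R$. This is false for large $R$.
\end{proof}

\begin{lemma}[Almost conservation law]\label{lem:gauss}
For any solution and $t<T$,
\begin{equation}\label{gauss}
\frac d{dt}\int\phi_{T-t}\,u(t)=\frac1{4\pi}\iint\mathcal K\Big(\frac x{\sqrt{T-t}},\frac y{\sqrt{T-t}}\Big)u(t,x)u(t,y)\,dx\,dy,
\end{equation}
where $\mathcal K$ is a fixed symmetric kernel with $|\mathcal K(x,y)|\lesssim(|x|\wedge1)(|y|\wedge1)$.
\end{lemma}

\begin{proof}
By scaling we may compute at $\tau=T-t=1$. Let $h=e^{-|x|^2/4}$. Then $\nabla\phi_1=2xh$ and $(\Delta-\partial_\tau)\phi_\tau|_{\tau=1}=8h-4$. Moreover,
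\[
2(x-y)\cdot(xh(x)-yh(y))=|x-y|^2(h(x)+h(y))+(|x|^2-|y|^2)(h(x)-h(y)).
\]
As the mass is $8\pi$, we have $\int(8h-4)u=\frac1{4\pi}\iint(2h(x)+2h(y)-2)u(x)u(y)$. So \eqref{weak} gives \eqref{gauss} with
\[
\mathcal K(x,y)=\frac{(|x|^2-|y|^2)(h(y)-h(x))}{|x-y|^2}+h(x)+h(y)-2 .
\]
If $|y|\le|x|/2$, then $(|x|^2-|y|^2)/|x-y|^2=1+O(|y|/|x|)$, and therefore
\[
|\mathcal K|\lesssim 1-h(y)+\frac{|y|}{|x|}(1-h(x))\lesssim(|x|\wedge1)(|y|\wedge1).
\]
If $|x|/2\le|y|\le|x|$, the fraction is at most $|x|^2h(y)$ by the mean value theorem, so $|\mathcal K|\lesssim|x|^2\wedge1$. The remaining cases follow by symmetry.
\end{proof}

\subsection{Regularization near a soliton}

\begin{lemma}\label{lem:local}
Let $u$ be a regular solution.
\begin{enumerate}
\item For each $S\ge2$ there are $\delta_S,C_S>0$ such that if $d(t_0)\le\delta_S$, then
\[
d(t)+|\lambda(t)/\lambda(t_0)-1|\le C_Sd(t_0)\qquad\text{for }t_0\le t\le t_0+S\lambda(t_0)^2 .
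\]
\item There are $\delta_*,C_*>0$ such that if $d\le\delta_*$ on $J=[t-2\lambda(t)^2,t]$, then $\cN(t)\le C_*\sup_Jn$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the symmetries, assume that $t_0=0$, $\lambda(0)=1$, and that $f=u-U$ satisfies $\|f(0)\|_X=d(0)=:\delta$. We have
\[
\partial_tf=\Delta f-\nabla\cdot(f\nabla\Phi_U+U\nabla\Phi_f+f\nabla\Phi_f).
\]
Duhamel's formula, \eqref{field} and $\|\nabla e^{t\Delta}\|_{X\to X}\lesssim t^{-1/2}$ give $\|f\|_X\lesssim_S\delta$ on $[0,S]$ if $\delta$ is small. This implies (1).

(2) In the same setting, differentiating the equation and repeating the argument gives $\|f\|_{C^3}+\|\partial_tu\|_{C^1}\lesssim\delta$ on $[1/2,2]$. At these times the maximum points of $u$ are close to $0$, where $u$ is uniformly concave. So the maximum point is unique and nondegenerate, and $|\xi|+|\lambda-1|\lesssim\delta$. Since $\frac d{dt}(8\lambda^{-2})=\partial_tu(\xi)$ and $\nabla^2u(\xi)\dot\xi=-\nabla\partial_tu(\xi)$, we get $\cN(1)\lesssim\delta$. In the original variables, $\cN(s+\lambda(s)^2)\lesssim n(s)$ whenever $d(s)$ is small.

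It remains to find $s\in J$ with $s+\lambda(s)^2=t$. The left side exceeds $t$ at $s=t$. If it also did at $s=t-2\lambda(t)^2$, we would have both $\lambda(s)^2>2\lambda(t)^2$ and $t\in[s,s+\lambda(s)^2]$, contradicting (1). We conclude by continuity.
\end{proof}

\section{Sequential soliton resolution}\label{sec:seq}

The result of this section is uniform with respect to the datum.

\begin{proposition}\label{prop:seq}
For every $\delta>0$ there is $K>0$ such that any solution that is regular on $[0,T]$ and has $T\ge K\lambda(T)^2$ satisfies $\min_{[0,T]}d\le\delta$.
\end{proposition}

We first extract ancient limits.

\begin{lemma}\label{lem:blow}
Let $u_k$ be solutions, regular on $[a_k,b_k]$, with $(b_k-a_k)/\lambda_k(b_k)^2\to\infty$. Along a subsequence there are $t_k\in(a_k,b_k]$ such that, with $l_k=\lambda_k(t_k)$, we have $(t_k-a_k)/l_k^2\to\infty$ and
\[
v_k(s,y)=l_k^2u_k(t_k+l_k^2s,\xi_k(t_k)+l_ky)\longrightarrow v(s,y).
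\]
The convergence holds in $C^\infty_{\rm loc}((-\infty,0]\times\R^2)$, and in $L^1\cap L^\infty$ for each $s\le0$. The limit is a regular solution of mass $8\pi$ on $(-\infty,0]$, with $v\le16$ and $v(0,0)=8$.
\end{lemma}

\begin{proof}
Let $t_k$ maximize $(t-a_k)/\lambda_k(t)^2$. Then $v_k(0,0)=8$, and $v_k\le16$ for $-(t_k-a_k)/(2l_k^2)\le s\le0$. By (F2), a subsequence converges in $C^\infty_{\rm loc}$ to some $v$ whose derivatives are all bounded in $L^1\cap L^\infty$. Mass at distance larger than $R$ contributes $O(1/R)$ to the field, so $\nabla\Phi_{v_k}\to\nabla\Phi_v$ locally uniformly. Thus $v$ is a regular ancient solution of mass in $(0,8\pi]$, and its mass is $8\pi$ by Lemma \ref{lem:moments}. Scheff\'e's lemma gives the convergence in $L^1$, and the uniform gradient bound upgrades it to $L^\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:seq}]
If the result fails, Lemma \ref{lem:blow} produces a regular ancient solution $v\le16$ with $d(s)\ge\delta$ for all $s\le0$. From now on $d$ and $\lambda$ refer to $v$. By \eqref{second} with $R^2=|s|$ and dominated convergence,
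\begin{equation}\label{ancientscale}
\lambda(s)^2=o(|s|)\qquad\text{as }s\to-\infty .
\end{equation}

\noindent\textbf{Step 1.} \emph{A truncated free energy.} For $R\ge2$ let $\alpha=R^{-2}$, $G=\frac1{4\pi}\log(1+R^2/|x|^2)$ and
\[
F(s)=\int(v+\alpha)\log\Big(1+\frac v\alpha\Big)-\frac12\int v\,(G*v).
\]
Since $v\le16$ and $\int v=8\pi$, we have $|F|\lesssim\log R$. Write $\nabla G*v=\nabla\Phi_v+b$, where $b=\frac1{4\pi}\nabla\log(R^2+|x|^2)*v$ satisfies $|\nabla b|\lesssim\alpha$. With $j=\nabla v-v\nabla\Phi_v$, so that $\partial_sv=\nabla\cdot j$, we compute
\begin{align*}
F'&=-\int\Big(\frac{j-\alpha\nabla\Phi_v}{v+\alpha}-b\Big)\cdot j\\
&=-\int\frac{|j|^2}{v+\alpha}+\alpha\int v\log\Big(1+\frac v\alpha\Big)-\alpha\int\frac{v|\nabla\Phi_v|^2}{v+\alpha}+\int b\cdot j .
\end{align*}
The second term is $O(\alpha\log R)$ and the third is nonpositive. The last is $O(\alpha)$ by the symmetrization used in \eqref{weak}. Integrating over $[-R^2,-1]$, where $\alpha\le|s|^{-1}$, we find
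\begin{equation}\label{diss}
\int_{-R^2}^{-1}\mathcal D(s)\,ds\lesssim\log R,\qquad\mathcal D(s)=\int\frac{|j|^2}{v+|s|^{-1}} .
\end{equation}

\noindent\textbf{Step 2.} \emph{A limit without dissipation.} By \eqref{diss}, there are $\tau_k\to\infty$ such that $\int_{-2\tau_k}^{-\tau_k}\mathcal D\lesssim1$. Cut $[-2\tau_k,-\tau_k]$ into equal pieces whose number tends to infinity slowly enough. By \eqref{ancientscale}, one piece $J_k$ satisfies $\int_{J_k}\mathcal D\to0$ and $|J_k|/\sup_{J_k}\lambda^2\to\infty$.

Apply Lemma \ref{lem:blow} to $v$ on $J_k$, and call $\bar v$ the limit. The rescaling leaves $\int\mathcal D\,ds$ unchanged, except that $|s|^{-1}$ becomes $l_k^2/|s|\to0$. Hence $\nabla\bar v=\bar v\nabla\Phi_{\bar v}$. As $\bar v(0,0)=8$, Gronwall's lemma along lines shows that $\bar v(0)>0$. Then $-\Delta\log\bar v(0)=\bar v(0)$, and $\bar v(0)$ is a soliton by (F3). This contradicts $d\ge\delta$.
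\end{proof}

\section{Linearized analysis around a slowly moving soliton}\label{sec:linear}

Fix $\bar N>0$. In this section all constants may depend on $\bar N$. We consider a solution that is regular on $[-1,0]$, with $\nu=\lambda(0)$ small enough in terms of $\bar N$, and positive numbers $N,\kappa$ such that
\begin{equation}\label{H}
\cN(t)\le N\le\bar N,\qquad\nu^2+\int(|x-\xi(t)|^4\wedge1)u(t)\le\kappa\qquad\text{for }t\in[-1,0].
\end{equation}
We write
\[
V=U_{\lambda,\xi},\qquad r=|x-\xi|,\qquad\rho=\sqrt{\lambda^2+r^2},\qquad\ell=|\log\nu|,\qquad A=N\nu^2\ell+\kappa .
\]
By \eqref{H} and \eqref{field},
\begin{equation}\label{slow}
\lambda\approx\nu,\qquad|\tu|\le N,\qquad|\dot\lambda|+|\dot\xi|+|\nabla\Phi_{\tu}|\lesssim N\nu,\qquad|\partial_tV|\lesssim NV .
\end{equation}
The goal of the section is the following estimate.

\begin{proposition}[Decay of the remainder]\label{prop:key}
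For every $\theta>0$ there is $C_\theta$ such that \eqref{H} implies
\[
n(0)\le\theta N+C_\theta\frac\kappa{\nu^2\ell}.
\]
\end{proposition}

\subsection{Weighted pointwise estimates}

\begin{lemma}\label{lem:point}
Under \eqref{H}, for $t\in[-1/2,0]$,
\[
\|\tu(t)\|_{L^1}\lesssim A,\qquad|\tu|+\mathbf 1_{\{\rho\le3\}}\,\rho|\nabla\tu|\lesssim\frac{N\nu^2}{\rho^2}+A .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{A barrier.} Let $P=\partial_t-\Delta+\nabla\Phi_u\cdot\nabla$. By \eqref{slow},
\begin{equation}\label{eq:tu}
P\tu-\tu^2=2V\tu-\nabla V\cdot\nabla\Phi_{\tu}-\partial_tV=O(NV).
\end{equation}
Since $\nabla\Phi_V=-4(x-\xi)/\rho^2$, the function $H=\lambda^2/\rho^2$ satisfies $-\Delta H+\nabla\Phi_V\cdot\nabla H=V/2$. Hence $PH\ge V/2-CH$.

Given $s\in[-1,0)$, let $h\ge0$ solve $Ph=0$ with $h(s)=|\tu(s)|$. Its mass is nonincreasing, and for $p\ge2$
\[
\frac d{dt}\int h^p=-\frac{4(p-1)}p\int|\nabla h^{p/2}|^2-\int uh^p .
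\]
The last term has a good sign, so Nash's iteration \cite{FS} applies as for the heat equation and gives $\|h(t)\|_{L^\infty}\lesssim\|\tu(s)\|_{L^1}/(t-s)$. For $C'$ large, $e^{C'(t-s)}(h+C'NH)$ is a barrier for $\pm\tu$ in \eqref{eq:tu}, viewed as a linear equation with bounded potential $\tu$. Therefore
\begin{equation}\label{barrier}
|\tu(t)|\lesssim NH+\frac{\|\tu(s)\|_{L^1}}{t-s},\qquad-1\le s<t\le0 .
\end{equation}

\noindent\textbf{Step 2.} \emph{The $L^1$ bound.} Let $r_0\le1$. Integrate \eqref{barrier} over $\{r<r_0\}$, and use
\begin{equation}\label{outer}
\int_{r>r_0}|\tu|\le\int_{r>r_0}(u+V)\lesssim\kappa r_0^{-4}.
\end{equation}
With $s=(t-1)/2$ and $r_0^2=c(t+1)$, the bounded function $Y(t)=(t+1)^2\|\tu(t)\|_{L^1}$ satisfies $Y(t)\le Cc^{-2}A+CcY(s)$. Taking $c$ small gives $\sup Y\lesssim A$. With \eqref{barrier}, this proves the bounds on $\|\tu\|_{L^1}$ and $|\tu|$ on $[-3/4,0]$.

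\smallskip
\noindent\textbf{Step 3.} \emph{The gradient.} Take a point with $\rho\le3$ and $t\ge-1/2$, and the backward parabolic cylinder of radius $c\rho$ at this point. In it $\rho$ varies by a bounded factor, $|\nabla\Phi_u|\lesssim1/\rho$ and $\rho^2|P\tu|\lesssim NH+A$. The interior gradient estimate concludes.
\end{proof}

\subsection{The inner zone}

The linearized operator at $U$ is
\[
Lf=\nabla\cdot(\nabla f-f\nabla\Phi_U-U\nabla\Phi_f)=\nabla\cdot(U\nabla\mathcal Mf),\qquad\mathcal Mf=\frac fU-\Phi_f,
\]
and $L\partial_iU=0$. We recall the positivity of $\mathcal M$, see \cite{RS}.

\begin{lemma}\label{lem:form}
If $\int f^2/U<\infty$ and $\int f=0$, then $\int f\mathcal Mf\ge0$. Equality holds only if $f$ is in the span of $\Lambda U$, $\partial_1U$ and $\partial_2U$.
\end{lemma}

\begin{proof}
By stereographic projection, $\frac U2|dy|^2$ is the metric of the unit sphere. The function $g=f/U$ has mean zero on $\mathbb S^2$, and $\int f\mathcal Mf=2\int_{\mathbb S^2}g\,(1-2(-\Delta_{\mathbb S^2})^{-1})g$. The first nonzero eigenvalue of $-\Delta_{\mathbb S^2}$ is $2$, with eigenspace spanned by $\Lambda U/U$ and the $\partial_iU/U$.
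\end{proof}

\begin{lemma}[Linear Liouville theorem]\label{lem:liouville}
Let $W$ be a continuous solution on $(-\infty,0]\times\R^2$ of
\begin{equation}\label{eq:W}
\partial_sW=LW+c(s)\Lambda U+b(s)\cdot\nabla U,\qquad b,c\in L^\infty .
\end{equation}
Assume that $|W|\lesssim\langle y\rangle^{-2}$, that $\nabla W(s,0)=0$, and that $W(s)$ has zero average on every circle centered at $0$. Then $W=0$.
\end{lemma}

\begin{proof}
Averaging over circles gives $c=0$. We have $|\nabla\Phi_W|\lesssim\langle y\rangle^{-1/2}$ and
\[
\partial_sW-\Delta W+\nabla\Phi_U\cdot\nabla W-2UW=(b-\nabla\Phi_W)\cdot\nabla U .
\]
Interior elliptic and parabolic estimates at scale $\langle y\rangle$ give, by induction on $j$, that $|\nabla^jW|\lesssim_j\langle y\rangle^{-2-j}$ and $|\nabla^{j+1}\Phi_W|\lesssim_j\langle y\rangle^{-j}$.

\smallskip
\noindent\textbf{Step 1.} \emph{$LW=0$.} The function $f=LW$ has zero circular averages, satisfies $|\nabla^jf|\lesssim_j\langle y\rangle^{-4-j}$, and solves $\partial_sf=Lf$. So $q=\mathcal Mf$ is bounded, with bounded gradient and zero circular averages. The energy $\mathcal E=\int fq$ is bounded and $\mathcal E'=-2\int U|\nabla q|^2$. Hence $\int U|\nabla q(s_k)|^2\to0$ for some $s_k\to-\infty$.

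Poincar\'e's inequality on circles gives $q(s_k)\to0$ in $L^2_{\rm loc}$, so $\mathcal E(s_k)\to0$. By monotonicity $\mathcal E\le0$, and Lemma \ref{lem:form} gives $f=\beta(s)\cdot\nabla U$. Finally, as the kernel in \eqref{KS} is odd,
\[
8\pi\beta=-\int y\,LW=\int(\nabla W-W\nabla\Phi_U-U\nabla\Phi_W)=0 .
\]

\noindent\textbf{Step 2.} \emph{$W=0$.} Fix $s$, and let $\Phi_W=O(\langle y\rangle^{1/2})$ be a primitive of $\nabla\Phi_W$. Then $p=\mathcal MW$ solves $\nabla\cdot(U\nabla p)=0$ and $|p|\lesssim\langle y\rangle^2$. The function $Z=\log|y|+|y|^2+|y|^4/4$ is a positive solution of the same equation for $|y|\ge1$. Thus $p\le\max_{\partial B_1}p+\eta Z$ there, for every $\eta>0$. So $p$ attains a global maximum and is constant.

It follows that $|W|\lesssim\langle y\rangle^{-7/2}$ and $\int W\mathcal MW=p\int W=0$. By Lemma \ref{lem:form}, $W=\beta'\cdot\nabla U$ for some $\beta'\in\R^2$, and $\nabla W(s,0)=0$ forces $\beta'=0$.
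\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}

Suppose that the estimate fails for some $\theta$. Since $n(0)\le N$, there is a sequence of solutions satisfying \eqref{H} along which
\[
n(0)>\theta N,\qquad\kappa=o(N\nu^2\ell).
\]
We omit the index of the sequence. As $\kappa\ge\nu^2$, we have $\nu\to0$. Also $A\approx N\nu^2\ell$ and $\kappa=o(A)$.

\smallskip
\noindent\textbf{Step 1.} \emph{The Pohozaev quantity.} For $t\in[-1/2,0]$ and $0\le r\le1$, let $m(t,r)$ and $\tilde m(t,r)$ be the integrals of $u$ and $\tu$ over $B_r(\xi(t))$, and set
\[
E=rm_r-2m+\frac{m^2}{4\pi}.
\]
This expression vanishes for the partial mass $8\pi r^2/\rho^2$ of $V$, so
\begin{equation}\label{E}
E=r\tilde m_r+\Big(\frac{4r^2}{\rho^2}-2\Big)\tilde m+\frac{\tilde m^2}{4\pi}.
\end{equation}
Let $\mathbf n$ be the outer normal. The average of $\partial_r\Phi_u$ on $\partial B_r(\xi)$ is $-m/(2\pi r)$, so integrating \eqref{KS} over the ball gives
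\[
m_t=\frac{E_r}r+g,\qquad g=\int_{\partial B_r(\xi)}\tu\,\Big(\dot\xi\cdot\mathbf n-\partial_r\Phi_{\tu}-\frac{\tilde m}{2\pi r}\Big).
\]
Here $u$ was replaced by $\tu$ in $g$ because the bracket has zero average. Applying $r\partial_r-2+m/(2\pi)$, we obtain
\begin{equation}\label{eq:E}
QE=rg_r+\Big(\frac m{2\pi}-2\Big)g,\qquad Q=\partial_t-\partial_r^2-\Big(\frac m{2\pi}-3\Big)\frac1r\partial_r .
\end{equation}
By \eqref{slow}, Lemma \ref{lem:point} and the interior gradient estimate for $-\Delta\nabla\Phi_{\tu}=\nabla\tu$, we have $\rho|\nabla^2\Phi_{\tu}|\lesssim\nu$. Thus the bracket in $g$ is $O(\nu)$, its radial derivative is $O(\nu/\rho)$, and
\begin{equation}\label{QE}
|QE|\lesssim|g|+r|g_r|\lesssim\nu\rho\Big(\frac{N\nu^2}{\rho^2}+A\Big)=\frac{o(A)}\rho .
\end{equation}

Lemma \ref{lem:point} and \eqref{E} give $|E|\lesssim A$. Fix $r_0\in(0,1)$. On $\{r_0/2\le r\le2\}$ the functions $\tu/A$ are uniformly Lipschitz in $x$. They tend to $0$ in $L^1(\{r\ge r_0/2\})$ by \eqref{outer}, and $\int\tu=0$. Hence $\tu$, $\tilde m$ and $E$ are $o(A)$ uniformly for $r_0\le r\le1$. Since $r_0$ is arbitrary,
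\begin{equation}\label{smallE}
\sup_{[-1/2,0]\times[0,1]}\rho|E|=o(A).
\end{equation}

\noindent\textbf{Step 2.} \emph{The logarithmic gain.} Since $|\tilde m|\lesssim\nu r$ by \eqref{slow}, we can write
\[
Q=\partial_t-\mathcal A+O(\nu)\partial_r,\qquad\mathcal A=\partial_r^2+\frac{r^2-3\lambda^2}{r\rho^2}\partial_r .
\]
Direct computations give
\[
\mathcal A\log\rho=-\frac{2\lambda^2}{\rho^4},\qquad
\mathcal A\rho=\frac1\rho-\frac{3\lambda^2}{\rho^3},\qquad
\mathcal A\frac1\rho=\frac{r^2+2\lambda^2}{\rho^5}\ge\frac1{\rho^3}.
\]
Therefore the function
\[
\Theta=\frac{15}\ell\log\frac{e\rho}\lambda-\rho-\frac{3\lambda^2}\rho
\]
satisfies $-\mathcal A\Theta\ge1/\rho$. Moreover $|\Theta_t|+\nu|\Theta_r|\lesssim1/\ell+\nu\to0$. As $\rho^{-1}\log(e\rho/\lambda)$ decreases for $\rho\in[\lambda,2]$, it is at least $\ell/3$ there. So, far enough along the sequence,
\[
Q\Theta\ge\frac1{2\rho},\qquad\Theta\ge\rho\qquad\text{on }[-1/2,0]\times[0,1].
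\]
By \eqref{QE} and \eqref{smallE}, the function $\hat E=(t+1/2)E$ satisfies $|Q\hat E|\le o(A)/\rho$. It vanishes at $t=-1/2$ and at $r=0$, and it is $o(A)$ at $r=1$. The maximum principle gives $|\hat E|\le o(A)\Theta$. The singularity of $Q$ at $r=0$ is harmless, because $\Theta>0$ prevents a first contact there. Since $A/\ell\approx N\nu^2$, we conclude that
\begin{equation}\label{gain}
|E|\le o(N\nu^2)\log\frac{e\rho}\lambda\qquad\text{on }[-1/4,0]\times[0,1].
\end{equation}

\noindent\textbf{Step 3.} \emph{The inner limit.} Let $W(s,y)=N^{-1}\tu(t,\xi+\lambda y)$ with $s=\int_0^t\lambda^{-2}$. The interval $t\in[-1/4,0]$ corresponds to intervals in $s$ that exhaust $(-\infty,0]$. The function $W(s)$ is bounded in $X\cap C^3$. With $c=\dot\lambda/(N\lambda)$ and $b=\dot\xi/(N\lambda)$, which are bounded by $1$, it solves
\[
\partial_sW=LW+c\Lambda U+b\cdot\nabla U+N\lambda^2\big[(cy+b)\cdot\nabla W-\nabla\cdot(W\nabla\Phi_W)\big].
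\]
By Lemma \ref{lem:point},
\begin{equation}\label{Wbounds}
|W|\le C\langle y\rangle^{-2}+C\nu^2\ell,\qquad\|W(s)\|_{L^1}\lesssim\ell .
\end{equation}
Along a subsequence, $b$ and $c$ converge weakly-$*$, and $W\to W_\infty$ locally uniformly together with two space derivatives. The fields converge locally uniformly thanks to the $L^{3/2}$ bound. So $W_\infty$ solves \eqref{eq:W} and $|W_\infty|\lesssim\langle y\rangle^{-2}$. By \eqref{ortho}, it vanishes with its gradient at $y=0$.

Divide \eqref{E} by $N\lambda^2$ and use \eqref{gain}. In the limit, $m_\infty(s,R)=\int_{B_R}W_\infty$ satisfies
\[
R\partial_Rm_\infty+\Big(\frac{4R^2}{1+R^2}-2\Big)m_\infty=0 .
\]
It is thus a multiple of $R^2/(1+R^2)^2$. As $W_\infty(s,0)=0$, it vanishes. Lemma \ref{lem:liouville} now gives $W_\infty=0$.

By \eqref{Wbounds}, the function $(|W|-C\langle y\rangle^{-2})_+$ is $O(\nu^2\ell)$ in $L^\infty$ and $O(\ell)$ in $L^1$, so it tends to $0$ in $X$. With the local convergence, this yields $n(0)/N\le\|W(0)\|_X\to0$, a contradiction. \qed

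\section{The universal bound}\label{sec:universal}

\begin{theorem}\label{thm:universal}
There is $K_*>0$ such that any solution on $[0,\infty)$ satisfies $\cN(t)\lesssim1/t$ whenever $t\ge K_*\lambda(t)^2$.
\end{theorem}

We first treat solutions that stay close to solitons, and then show that closeness at one time persists.

\begin{lemma}\label{lem:apriori}
There are $\delta_0\in(0,\delta_*]$ and $C_0>0$ such that if $u$ is regular and $d\le\delta_0$ on $[t_0,t_1]$, then $n(t_1)\le C_0/(t_1-t_0)$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $\sup_{[t_0,t_1]}d\to0$ and $(t_1-t_0)n(t_1)\to\infty$.

\smallskip
\noindent\textbf{Step 1.} \emph{Rescaling.} Move the origin of time to a maximum point of $(t-t_0)n(t)$, and rescale so that $n(0)=1$. Then $n\le2$ on intervals that exhaust $(-\infty,0]$, and $\nu^2=\lambda(0)^2=d(0)\to0$. We may assume that $\xi(0)=0$.

Fix $S\ge1$. By Lemma \ref{lem:local}(2), $\cN(t)\le\bar N:=2C_*$ at every $t\in[-S-1,0]$ with $\lambda(t)\le1$. Since $\cN$ controls $|\dot\lambda|/\lambda$, a continuity argument shows that, far enough along the sequence,
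\[
\cN\le\bar N,\qquad\lambda+|\xi|\lesssim_S\nu\qquad\text{on }[-S-1,0].
\]
On this interval $\int_{B_1}|\tu|\lesssim\|\tu\|_{L^{3/2}}\lesssim_S\nu^{4/3}$. As $\int\tu=0$, also $\int_{|x|>1}u\lesssim_S\nu^{4/3}$. Hence
\begin{equation}\label{m1}
\int(|x|\wedge1)u(t)\lesssim_S\nu\qquad\text{on }[-S-1,0].
\end{equation}

\noindent\textbf{Step 2.} \emph{The tail is small.} Take $N=\bar N$, and let $\kappa$ be the smallest number allowed in \eqref{H}. Let $t\in[-1,0]$. By Lemma \ref{lem:gauss}, \eqref{m1} and $\phi_{S+2}-\phi_{S+1}\le\phi_{S+1}/S$,
\begin{align*}
\int(\phi_2-\phi_1)u(t)&=\int(\phi_{S+2}-\phi_{S+1})u(t-S)+O_S(\nu^2)\\
&\le\frac1S\int\phi_{S+1}u(t-S)+O_S(\nu^2)=\frac1S\int\phi_1u(t)+O_S(\nu^2).
\end{align*}
We have $\phi_2-\phi_1\approx|x|^4\wedge1$. By \eqref{second} and Lemma \ref{lem:point},
\[
\int\phi_1u(t)\lesssim\int\phi_1u(0)\lesssim\nu^2\ell+\|\tu(0)\|_{L^1}\lesssim\nu^2\ell+\kappa .
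\]
Thus $\kappa\le CS^{-1}(\nu^2\ell+\kappa)+O_S(\nu^2)$, with $C$ independent of $S$. As $S$ is arbitrary, $\kappa=o(\nu^2\ell)$. Proposition \ref{prop:key} with $\theta=1/(2\bar N)$ then gives $1=n(0)\le1/2+o(1)$, which is absurd.
\end{proof}

\begin{lemma}[Orbital stability]\label{lem:stab}
There is $\delta_1>0$ such that if $u$ is regular on $[t_0,\infty)$ and $d(t_0)\le\delta_1$, then $d(t)\le\delta_0$ for all $t\ge t_0$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $d(t_0)\to0$ and a first time $t_1>t_0$ at which $d=\delta_0$. Rescale so that $\lambda(t_1)=1$. Lemma \ref{lem:apriori} gives $t_1-t_0\le C_0/\delta_0$, while Lemma \ref{lem:local}(1) gives $(t_1-t_0)/\lambda(t_0)^2\to\infty$. So $\lambda(t_0)\to0$. Since $d(t_0)\to0$ and $u$ has the same mass as $U$, it follows that $\inf_a\int(|x-a|^2\wedge1)u(t_0)\to0$. By \eqref{second}, this contradicts $\lambda(t_1)=1$.
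\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
Assume first that $u$ is regular on $[0,\infty)$. Take $\delta_1$ small, let $K$ be given by Proposition \ref{prop:seq} for $\delta=\delta_1$, and suppose that $t\ge4(K+1)\lambda(t)^2$. Let $T<t$ be the first time at which $T=K\lambda(T)^2$. There is $t_0\le T$ with $d(t_0)\le\delta_1$, and $t_0\le K\lambda(t_0)^2$ by the choice of $T$. By Lemma \ref{lem:stab}, $d\le\delta_0$ on $[t_0,\infty)$.

If we had $t\le t_0+\lambda(t_0)^2$, Lemma \ref{lem:local}(1) would give $t\le(K+1)\lambda(t_0)^2\le2(K+1)\lambda(t)^2$, which is false. So $t-t_0\ge t_0/K$, that is,
\[
t-t_0\ge\frac t{K+1}\ge4\lambda(t)^2 .
\]
Lemma \ref{lem:apriori} gives $n\le2C_0(K+1)/t$ on $[t-2\lambda(t)^2,t]$, and Lemma \ref{lem:local}(2) gives $\cN(t)\lesssim1/t$. For a general datum we apply this to $u(\cdot+t/2)$, with $K_*=8(K+1)$.
\end{proof}

\begin{proof}[Proof of \eqref{main:univ} and of Corollary \ref{cor:ancient}]
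If $t\ge K_*\lambda^2$, then $\|\tu\|_{L^\infty}\le\cN\lesssim1/t$. Otherwise $\|\tu\|_{L^\infty}\le8/\lambda^2\le8K_*/t$. This is \eqref{main:univ}.

In Corollary \ref{cor:ancient}, the mass is $8\pi$ by (F1) and Lemma \ref{lem:moments}. Starting from a time $t_0\to-\infty$, we get $\|\tu(t)\|_{L^\infty}\le C/(t-t_0)\to0$. So each $u(t)$ is a soliton, and $u$ is constant in time by uniqueness.
\end{proof}

\section{Refined convergence}\label{sec:refined}

\subsection{Precise asymptotic behaviour and proof of the main theorem}

The remaining assertions of Theorem \ref{main} are invariant under the symmetries. We may therefore prove them at time $1$, assuming that
\[
a(1)=0,\qquad\eps:=\mu(1)\le\eps_*,
\]
with $\eps_*$ as small as needed. We write $V(t)=U_{\lambda(t),\xi(t)}$ and
\[
\sigma^2=\frac\eps{|\log\eps|},\qquad\cR(t)=\mu'(t)+\frac{\lambda(t)^2}t .
\]

\noindent\textbf{Step 1.} \emph{Rough bounds.} By \eqref{second},
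\begin{equation}\label{r1}
\lambda(t)^2\lesssim\int(|x|^2\wedge1)u(t)\lesssim\eps\qquad\text{for }0<t\le1 .
\end{equation}
Let $\eps^{1/4}/2\le t\le1$. Then $t/\lambda^2\gtrsim\eps^{-3/4}$, so $\cN(t)\lesssim1/t$ by Theorem \ref{thm:universal}. In particular $u\ge V/2$ on the ball of center $\xi$ and radius $c(\lambda^2t)^{1/4}\gg\lambda$. Thus $B_\lambda(\xi)$ carries a mass at least $2\pi$, and \eqref{r1} gives $|\xi|\lesssim\sqrt\eps$. Integrating over the larger ball,
\[
\lambda^2\log\frac t{\lambda^2}\lesssim\int(|x-\xi|^2\wedge1)u(t)\lesssim\eps .
\]

Now let $\eps^{1/4}\le t\le1$. After rescaling $[t/2,t]$ to $[-1,0]$, the hypothesis \eqref{H} holds with a universal $\bar N$ and with $\kappa+\nu^2\ell\lesssim\eps/t$. Lemma \ref{lem:point} gives $\|\tu(t)\|_{L^1}\lesssim\eps/t$. Since $\int x\chi V=8\pi\xi+O(\lambda^2)$, the estimate \eqref{first} shows that
\begin{equation}\label{center}
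\Big|8\pi\xi(t)-\int x\chi u_0\Big|\lesssim\lambda(t)^2+\|\tu(t)\|_{L^1}+\sup_{0\le s\le1}\int_{|x|>1}u(s).
\end{equation}
The minimality of $a(1)=0$ gives $\int xe^{-|x|^2/4}u_0=0$, whence $|\int x\chi u_0|\lesssim\eps$. Altogether,
\begin{equation}\label{r2}
\lambda(t)\lesssim\sigma,\qquad|\xi(t)|+\|\tu(t)\|_{L^1}\lesssim\frac\eps t\le\eps^{3/4}\qquad\text{for }\eps^{1/4}\le t\le1 .
\end{equation}
At $t=1$ this proves the bound on the position in \eqref{main:law}. By \eqref{r2}, \eqref{r1} and Cauchy--Schwarz,
\begin{equation}\label{r3}
\int(|x|\wedge1)u(t)\lesssim\begin{cases}\sigma&\text{if }\eps^{1/4}\le t\le1,\\ \sqrt\eps&\text{if }0\le t\le\eps^{1/4}.\end{cases}
\end{equation}

\noindent\textbf{Step 2.} \emph{The scale.} Apply Lemma \ref{lem:gauss}, with $T=1$ and centered at $\xi(1)$, both to $u$ and to the stationary solution $V(1)$. Since $0\le\phi_\tau\le4\tau$, the boundary terms at $t=1$ vanish. Subtracting the two identities,
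\begin{equation}\label{compare}
\Big|\int\phi_1(x-\xi(1))\,(u_0-V(1))\Big|\lesssim\int_0^1\frac{p_+(t)p_-(t)}{1-t}\,dt,
\end{equation}
where
\[
p_\pm(t)=\int\big(|x-\xi(1)|\wedge\sqrt{1-t}\big)\,|u(t)\pm V(1)| .
\]
Both $p_+$ and $p_-$ obey the bounds \eqref{r3}. On $[1/2,1]$ we have $\cN\lesssim1$, so $|V(t)-V(1)|\lesssim(1-t)V(1)$ and
\[
p_-(t)\lesssim(1-t)\sigma+\eps\sqrt{1-t}\lesssim\sigma\sqrt{1-t}.
\]
The right side of \eqref{compare} is therefore $O(\sigma^2+\eps^{5/4})=O(\sigma^2)$.

As $0$ is a critical point in \eqref{def:mu} and $\nabla^2\phi_1$ is bounded, $\int\phi_1(x-\xi(1))u_0=\eps+O(\eps^2)$. The mass of $U_{\lambda,0}$ outside $B_{\sqrt s}$ is $8\pi\lambda^2/(\lambda^2+s)$, so as $\lambda\to0$,
\begin{equation}\label{explicit}
\int\phi_1U_{\lambda,0}=8\pi\lambda^2\int_0^\infty\frac{e^{-s/4}}{\lambda^2+s}\,ds=8\pi\lambda^2\Big(\log\frac4{\lambda^2}-\gamma+o(1)\Big).
\end{equation}
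Hence $\eps=8\pi\lambda(1)^2\log\lambda(1)^{-2}+O(\sigma^2)$. This forces $\lambda(1)\approx\sigma$, and dividing by $8\pi\lambda(1)^2$ completes the proof of \eqref{main:law}.

\smallskip
\noindent\textbf{Step 3.} \emph{The tail.} For $1/8\le t\le2$, any minimizer in \eqref{def:mu} satisfies $|a|^2\wedge1\lesssim\int(\phi_t(x)+\phi_t(x-a))u_0\lesssim\eps$. On a ball $\{|a|\lesssim\sqrt\eps\}$, the Hessian of the minimized function is $16\pi\,\mathrm{Id}+O(\eps)$. So $a(t)$ is unique and smooth, and by \eqref{phi}
\begin{equation}\label{muprime}
\mu'(t)=\int(\partial_t\phi_t)(x-a(t))\,u_0\approx\int\Big(\frac{|x-a(t)|^4}{t^2}\wedge1\Big)u_0 .
\end{equation}
On $[1/4,1]$ we have $|a(t)|^4\lesssim\eps^2$ and $\lambda(t)\approx\lambda(1)$. Therefore
\begin{equation}\label{doubling}
\cR(t)\approx\int(|x|^4\wedge1)u_0+\sigma^2\approx\cR(1),\qquad\mu(t)\approx\mu(1)\qquad\text{for }\tfrac14\le t\le1 .
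\end{equation}
For $\tau\ge1$, \eqref{r1} gives $\int(|x|\wedge\sqrt\tau)u(t)\le\int(|x|\wedge1)u(t)+C\eps\sqrt\tau$. Lemma \ref{lem:gauss} and \eqref{r3} then yield
\begin{equation}\label{transfer}
\Big|\int\phi_\tau u(t)-\int\phi_{\tau+t}u_0\Big|\lesssim\frac{\sigma^2}\tau+\eps^2\qquad\text{for }\tau\ge1,\ 0\le t\le1 .
\end{equation}
Taking the difference between $\tau=2$ and $\tau=1$, we get
\begin{equation}\label{tail}
\sup_{0\le t\le1}\int(|x|^4\wedge1)u(t)\lesssim\cR(1).
\end{equation}

\noindent\textbf{Step 4.} \emph{Lower bounds.} Let $V'=U_{\lambda',\xi'}$ be any soliton with $D':=\|u(1)-V'\|_{L^1}\le\|\tu(1)\|_{L^1}$. Then $\|V'-V(1)\|_{L^1}\lesssim\eps$, so $\lambda'\approx\sigma$ and $|\xi'|\lesssim\sigma$. By \eqref{muprime} and \eqref{transfer},
\[
\mu'(1)\lesssim\int(\phi_3-\phi_2)u_0\le\int(\phi_2-\phi_1)u(1)+C\sigma^2\lesssim D'+\sigma^2 .
\]
For $\tau\ge1$ we have $0\le\phi_{2\tau}-\phi_\tau\le4\tau$, and $\phi_{2\tau}-\phi_\tau\gtrsim\tau$ where $|x|\ge\sqrt\tau$. By concavity, $\phi_{2\tau+1}-\phi_{\tau+1}\le\tau\,\partial_t\phi_t|_{t=1}$. Using \eqref{transfer} again,
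\[
\sigma^2\lesssim\int(\phi_{2\tau}-\phi_\tau)V'\lesssim\tau D'+\tau\mu'(1)+\frac{\sigma^2}\tau+\eps^2 .
\]
For a large universal $\tau$ and small $\eps_*$, the last two terms are absorbed. Taking the infimum over $V'$ proves \eqref{main:lower}. We now fix $\eps_*$.

\smallskip
\noindent\textbf{Step 5.} \emph{Upper bounds.} By \eqref{tail}, after rescaling $[1/2,1]$ to $[-1,0]$, the hypothesis \eqref{H} holds with $\kappa\approx\cR(1)$ and $\nu^2\ell\approx\eps$. We apply Proposition \ref{prop:key} and Lemma \ref{lem:point}, and return to the original variables. For all $t\ge t_*$ and $\theta>0$,
\begin{equation}\label{iterate}
n(t)\le\theta\sup_{[t/2,t]}\cN+C_\theta\frac{\cR(t)}{\mu(t)},\qquad
\|\tu(t)\|_{L^1}\lesssim\mu(t)\sup_{[t/2,t]}\cN+\cR(t).
\end{equation}
Let $Y=\mu\cN/\cR$. By Theorem \ref{thm:universal} and \eqref{main:law}, $Y\lesssim\mu/\lambda^2\lesssim\log(t/\mu)$. So $Y$ is locally bounded on $[t_*,\infty)$, and it is bounded by a universal constant on $[t_*,4t_*]$, where $\mu/t\ge\eps_*/4$.

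For $t\ge4t_*$, Lemma \ref{lem:local}(2) applies because $d\lesssim\lambda^2/t$ is small. Together with \eqref{iterate} and \eqref{doubling}, it gives
\[
Y(t)\le C\theta\sup_{[t/4,t]}Y+C'_\theta .
\]
Choosing $C\theta=1/2$, we obtain $Y\lesssim1$ on $[t_*,\infty)$. This is the $L^\infty$ bound in \eqref{main:rate}. The $L^1$ bound follows from \eqref{iterate} and \eqref{doubling} for $t\ge2t_*$, and is trivial on $[t_*,2t_*]$, where $\cR\gtrsim1$. Theorem \ref{main} is proved. \qed

\subsection{Proofs of Corollaries \ref{cor:finite} and \ref{cor:class}}

Let $\mu_0(t)=\int\phi_tu_0$, so that $\mu\le\mu_0=o(t)$. Integrating $|a|^2\wedge t\lesssim\phi_t(x)+\phi_t(x-a)$ against $u_0$ gives
\begin{equation}\label{abound}
|a(t)|^2\lesssim\mu_0(t)\qquad\text{for large }t .
\end{equation}
By \eqref{main:rate} and \eqref{tail}, the right side of \eqref{center} at $t=1$ is $O(\cR(1))$. In the original variables, this reads
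\[
8\pi(\xi-a)=\int(x-a)\chi\Big(\frac{x-a}{\sqrt t}\Big)u_0+O(\sqrt t\,\cR).
\]
If the first moment of $u_0$ is finite, we deduce that for large $t$
\begin{equation}\label{center2}
|\xi(t)-x^*|\lesssim\sqrt t\,\cR(t)+\int_{|x|>\sqrt t/2}|x|u_0 .
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
(1) By \eqref{abound}, $a(t)$ is bounded for large $t$. Using $0\le|x|^2-\phi_t\lesssim|x|^2\wedge(|x|^4/t)$ and \eqref{muprime},
\[
|\mu_\infty-\mu(t)|+t\mu'(t)\lesssim_{u_0}\eta(t):=\int\langle x\rangle^2\Big(\frac{\langle x\rangle^2}t\wedge1\Big)u_0\to0 .
\]
The asymptotics of $\lambda$ follow from \eqref{simple}. Then $\cR=o(1/t)$, and we conclude with \eqref{main:rate} and \eqref{center2}.

(2) Choose radii $R_k\ge2$, $k\ge1$, with $\omega(R_k^2)+1/\log R_k\le4^{-k}$. Let $u_0$ be a sum of densities of mass $2^{-k}R_k^{-2}$ on the annuli $\{R_k\le|x|\le2R_k\}$, with the rest of the mass in $B_1$. Its second moment is finite. At $t=R_k^2$ with $k$ large, $t\mu'\gtrsim2^{-k}$ by \eqref{muprime}, while $\lambda^2\lesssim4^{-k}$. By \eqref{main:lower}, $tD(t)/\omega(t)\gtrsim2^k$.

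(3) Dominated convergence now gives $\eta=o(1/\log t)$. So $\mu'=o(\lambda^2/t)$, and the bounds on the remainder follow from \eqref{main:rate} and \eqref{main:lower}.

For the scale, we return to \eqref{compare}, as the time normalized to $1$ tends to infinity. For fixed $t\in(0,1)$, we have $\lambda(t)/\lambda(1)\to1$ by (1), and $|\xi(t)|+\|\tu(t)\|_{L^1}=o(\sigma)$ by \eqref{r2}. Hence $p_-(t)=o(\sigma)$. On $[\eps^{1/4},1]$ the integrand is $O(\sigma^2/\sqrt{1-t})$, so the right side of \eqref{compare} is $o(\sigma^2)$ by dominated convergence. With \eqref{explicit}, in the original variables,
\[
\frac{\mu(t)}{8\pi\lambda^2}=\log\frac{4t}{\lambda^2}-\gamma+o(1).
\]
It remains to insert $\mu(t)=\mu_\infty+o(\lambda^2)$ on the left and $\lambda^2\sim\mu_\infty/(8\pi\log t)$ on the right.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:class}]
If the second moment is finite, then $I$ is bounded and $\lambda\to0$, so all three equivalences hold. Assume that it is infinite, so that $\mu_0\to\infty$. For every $R$,
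\[
\int\sqrt{\phi_t}\,u_0\le8\pi R+\Big(\mu_0\int_{|x|>R}u_0\Big)^{1/2},
\]
so the left side is $o(\sqrt{\mu_0})$. Since $\sqrt{\phi_t}$ is $1$-Lipschitz, $\mu\ge\mu_0-2|a|\int\sqrt{\phi_t}\,u_0$. With \eqref{abound}, this gives
\begin{equation}\label{laplace}
\mu(t)\sim\mu_0(t)=\int_0^\infty e^{-s/4t}\,\mathfrak m(s)\,ds\approx I(\sqrt t),\qquad\mathfrak m(s)=\int_{|x|^2>s}u_0 .
\end{equation}
The function $z\mapsto z/\log(t/z)$ increases on $(0,t)$, and equals $c+o(1)$ at $z=c\log t$. So by \eqref{simple}, for $l\in[0,\infty]$, we have $\lambda^2\to l$ if and only if $\mu_0(t)/(8\pi\log t)\to l$. This proves the equivalences (1) and (3).

Next, $I(R)=\int_0^{R^2}\mathfrak m$. By Karamata's theorem \cite[Section XIII.5]{Fe}, for $c>0$ the Laplace transform in \eqref{laplace} is asymptotic to $c\log t$ if and only if $\int_0^S\mathfrak m\sim c\log S$. Thus $\lambda\to\lambda_0$ if and only if $I(R)\sim16\pi\lambda_0^2\log R$. In that case the first moment is finite and $\sqrt t\,\cR\lesssim\mu/\sqrt t\to0$, so $\xi\to x^*$ by \eqref{center2}. With \eqref{simple}, this proves (2).

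Finally, if $\mathfrak m(s)\sim cs^{-\beta/2}$, then $\mu\sim c\,\Gamma(1-\beta/2)(4t)^{1-\beta/2}$ and $\log(t/\mu)\sim\frac\beta2\log t$. The last formula follows from \eqref{simple}.
\end{proof}

\end{document}
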